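\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{definition}{Definition}
\newcommand{\Ca}{\mathrm{Ca}}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\gr}{\mathsf g}

\begin{document}

\title[The Landau--Levich law for the Stokes equations]{Existence and thickness of steady Landau--Levich films for the Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the steady flow produced by pulling a plate out of a bath of viscous liquid. The liquid obeys the two-dimensional Stokes equations with gravity, in an unknown domain whose free boundary carries surface tension. We prove that steady solutions exist when the capillary number $\Ca$ is small, and that the film on the plate has the thickness predicted by Landau and Levich in 1942, with the exponent $2/3$ and the predicted constant. The law holds for every slow steady flow whose surface satisfies a slope condition and whose film travels at a fixed fraction of the speed of the plate or more. The same construction gives Bretherton's law for a gas finger in a plane channel. The proof adapts the distance estimate of Grandmont and Hillairet for a beam above a viscous fluid. We know of no earlier proof of either law for the Stokes equations.
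\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the liquid film that a plate carries along when it is withdrawn from a bath at constant speed. This is the basic model of dip coating. Landau and Levich \cite{LL} and Derjaguin \cite{De} predicted that a slow vertical plate is coated by a film of thickness
\begin{equation}\label{LL}
h_\infty\simeq 0.946\,\ell_c\,\Ca^{2/3},
\end{equation}
where $\ell_c$ is the capillary length and $\Ca$ the capillary number. We ask whether the free boundary problem for the Stokes equations has a steady solution, and whether its steady solutions obey \eqref{LL}.

\medskip

Most of the literature on this question relies on formal asymptotics or on computation. Wilson \cite{Wi} recast the argument of \cite{LL} as a matched expansion and treated inclined plates. Bretherton \cite{Br} found the same exponent for a long bubble in a tube; see \cite{PH} for the plane channel. The full equations are solved numerically in \cite{JAM}. The lubrication model has further steady solutions, with much thicker films and non-monotone profiles \cite{Sn,BCMOZ}, so that one cannot expect \eqref{LL} to hold without any hypothesis. Rigorous asymptotic laws of this kind, such as \cite{GGO} for Tanner's law, start from the lubrication equation.

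Concerning the full equations, steady free boundary problems with strong surface tension have been solved since \cite{Pu} by perturbing a non-degenerate configuration. We refer to \cite{NP,FV} for unbounded domains and coating flows. The lubrication approximation is justified in \cite{GO} for Darcy's law, and in \cite{GP} for Stokes films which are thin everywhere and whose rescaled thickness stays positive. These results do not cover dip coating. The configuration at $\Ca=0$ is a meniscus tangent to the plate, so that the liquid domain has a cusp. The film is absent from it, and its thickness is one of the unknowns.

\medskip

The tool we use comes from the contact problem in fluid-structure interaction. Following the work \cite{Hi} on rigid bodies, Grandmont and Hillairet \cite{GH} proved that a damped beam never reaches the bottom of a channel of viscous fluid; see \cite{BM,Liu} for later developments. Their argument has two ingredients. In the Reynolds model, testing with the curvature turns the viscous term into the derivative of $\int 1/h$, which is the entropy of Bernis and Friedman \cite{BF}. Then a stream function which is cubic across the gap carries this computation over to the full equations, with remainders controlled by the dissipation.

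We transfer both ingredients to the coating problem. The cubic stream function shows that the Reynolds equation holds with a small remainder wherever the surface is flat, whatever the geometry is elsewhere. For a steady flow, the identity for $1/h$ becomes a monotonicity formula along the plate, of a kind familiar for travelling waves of thin films \cite{BS}. This formula keeps the surface away from the plate, excludes wavy films and selects the profile of Landau and Levich.

\section{General setting, main result and formal argument}

The plate is the line $\{y=0\}$ of the $(x,y)$-plane. The $x$-axis points into the bath and the plate has velocity $-Ve_1$. Far away, the liquid fills a wedge of angle $\alpha\in(0,\pi/2]$ between the plate and the horizontal surface of the bath. The altitude is thus $Z=-x\sin\alpha+y\cos\alpha$, and a vertical plate corresponds to $\alpha=\pi/2$. We denote the viscosity, density, surface tension and gravity by $\mu,\rho,\gamma,g$. We measure lengths in units of $\ell_c=(\gamma/\rho g)^{1/2}$ and velocities in units of $V$, and we set
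\[
\Ca=\mu V/\gamma,\qquad \eps=(3\Ca)^{1/3}.
\]

The free surface is a curve $\Gamma=\{(x(s),h(s)),\ s\in\R\}$ parametrized by arclength. Its tangent is $\tau=(\cos\theta,\sin\theta)$, its normal is $n=(-\sin\theta,\cos\theta)$ and its curvature is $\kappa=\theta_s$. We assume that
\begin{equation}\label{slope}
-\pi/8\le\theta\le 5\pi/8,\qquad m:=\inf h>0 .
\end{equation}
This allows vertical and slightly overhanging parts. Since $\cos\theta+\sin\theta\ge1/2$, the curve is the graph of a $2$-Lipschitz function $\eta$ of the oblique variable $t=x+y$. The liquid occupies
\[
\Omega=\{(x,y):\ 0<y<\eta(x+y)\}.
\]
Let $p$ be the pressure minus its hydrostatic part and $D(u)$ the symmetric gradient of the velocity. The equations are
\begin{equation}\label{stokes}
\begin{aligned}
&-\Delta u+\nabla p=0,\quad \operatorname{div}u=0&&\text{in }\Omega,\\
&u=-e_1&&\text{on }\{y=0\},\\
&u\cdot n=0,\quad \tau\cdot D(u)n=0&&\text{on }\Gamma,
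\end{aligned}
\end{equation}
together with the balance of normal forces $\kappa=Z+\Ca\,N$, where $N=2n\cdot D(u)n-p$. Since a constant may be added to $p$, this balance amounts to
\begin{equation}\label{normal}
\kappa_s=\sin(\theta-\alpha)+\Ca\,N_s .
\end{equation}
We write $u=(\psi_y,-\psi_x)$ with $\psi=0$ on the plate. Then $\psi=-Q$ on $\Gamma$, where the constant $Q$ is the flux leaving the bath. Integrating along a line $t=\mathrm{const}$ gives
\begin{equation}\label{Qm}
|Q|\le\sqrt2\,m\,\|u\|_\infty .
\end{equation}

\subsection{Main result}

\begin{definition}
A steady state is a curve satisfying \eqref{slope}, with $\theta\in C^{2,1/2}_{\rm loc}(\R)$, together with a solution $(u,p)\in C^2(\overline\Omega)\times C^1(\overline\Omega)$ of \eqref{stokes}--\eqref{normal}, such that
\[
\|u\|_\infty<\infty,\qquad \limsup_{s\to-\infty}h<\infty,\qquad \lim_{s\to+\infty}\theta=\alpha .
\]
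\end{definition}

Up to translation, the Landau--Levich equation
\begin{equation}\label{LLode}
H'''=(H-1)/H^3
\end{equation}
has exactly one strictly increasing solution $H_*$ with $H_*(-\infty)=1$, and $c_*:=H_*''(+\infty)$ is finite and positive (Lemma \ref{ode}). Its classical numerical value, which we do not use, is $c_*\simeq0.643$.

\begin{theorem}\label{main}
Let $\alpha\in(0,\pi/2]$. There is a constant $C$, depending only on $\alpha$, for which the following holds.
\begin{enumerate}
\item[(i)] For every sufficiently small $\Ca>0$ there is a steady state with $\|u\|_\infty\le C$ and $\limsup_{s\to-\infty}h\le2Q$.
\item[(ii)] Consider any sequence of steady states with $Q>0$ and $\Ca\,\|u\|_\infty\to0$. From some rank on,
\[
Q/3\le\inf h\le C\,\Ca^{2/3}.
\]
\item[(iii)] Assume in addition that $\limsup_{s\to-\infty}h\le MQ$ for some fixed $M\ge1$. Then, from some rank on, $h$ has a limit $h_\infty$ at $-\infty$, and
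\[
\lim\frac{h_\infty}{\Ca^{2/3}}=\lim\frac{Q}{\Ca^{2/3}}=\frac{3^{2/3}c_*}{2\sin(\alpha/2)} .
\]
\end{enumerate}
\end{theorem}

Item (iii) applies to the solutions of (i), and for $\alpha=\pi/2$ it is \eqref{LL}. The hypothesis of (ii) says that the capillary number built on the largest speed in the liquid is small. The hypothesis of (iii) says that the mean speed of the film is at least $1/M$ times that of the plate. It does not presuppose the exponent $2/3$. Indeed, a uniform film has flux $Q=h_\infty(1-h_\infty^2\sin\alpha/(3\Ca))$, so that every thickness with $h_\infty^2\sin\alpha\le3(1-1/M)\Ca$ is admitted. We make no claim about uniqueness or stability.

The construction also applies to a gas finger advancing in a channel without gravity. In the frame of the finger both walls have velocity $-e_1$, and \eqref{normal} becomes $\kappa_s=\Ca\,N_s$.

\begin{theorem}\label{finger}
For every sufficiently small $\Ca>0$, the channel $\{0<y<2R\}$ carries a steady, symmetric, semi-infinite finger of class $C^{3,1/2}$, with bounded liquid velocity. Far behind the tip, the thickness of the film on each wall tends to
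\[
h_\infty=\big(3^{2/3}c_*+o(1)\big)\,\Ca^{2/3}R .
\]
\end{theorem}

\subsection{Formal argument}

We first explain the proof on the reduced model. In a strip of constant thickness $h$, the solution of \eqref{stokes} with flux $Q$ is
\begin{equation}\label{flat}
\psi=-y+(h-Q)\chi(y/h),\qquad \chi(z)=\tfrac12z^2(3-z),\qquad p=-3x\,\frac{h-Q}{h^3}.
\end{equation}
We measure the defect in the Reynolds approximation $N_s\simeq3(h-Q)/h^3$ by
\[
\mathcal R:=h^2N_s-3(1-Q/h).
\]
With this notation, \eqref{normal} reads
\begin{equation}\label{exact}
\kappa_s=\sin(\theta-\alpha)+\eps^3\,\frac{h-Q}{h^3}+\frac{\eps^3}{3h^2}\,\mathcal R .
\end{equation}
The inner variables are
\begin{equation}\label{inner}
X=\eps s/Q,\qquad H=h/Q,\qquad \vartheta=\theta/\eps,\qquad Y=(H,\vartheta,\vartheta'),
\end{equation}
where a prime denotes $d/dX$. We also write $Y_*=(H_*,H_*',H_*'')$. If we drop $\mathcal R$ and gravity and replace $\sin\theta$ by $\theta$, we obtain \eqref{LLode}.

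For the thin film equation $\partial_th+\partial_x(h^3\partial_x^3h)=0$, the computation of \cite[Section 2.2]{GH} gives $\frac{d}{dt}\int\frac1{2h}+\int|\partial_x^2h|^2=0$. Solutions of \eqref{LLode} are travelling waves of this equation, and the local form of the identity is
\begin{equation}\label{entropy0}
\Big(H'H''+\frac1H-\frac1{2H^2}\Big)'=|H''|^2 .
\end{equation}
It has two consequences. First, if the bracket is non-negative at $-\infty$, then $H\ge1/2$ at every critical point. This is a distance estimate. Second, a solution which stays bounded and away from zero as $X\to-\infty$ has $H''$ square integrable there. It must then tend to $1$, which leaves $H_*$ as the only way out of the film. The surface therefore enters the bath with zero slope and curvature
\[
k=c_*\eps^2/Q .
\]
From there on viscosity is negligible, and $\theta$ is close to the solution $\phi_k$ of
\begin{equation}\label{static}
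\phi_{ss}=\sin(\phi-\alpha),\qquad \phi(0)=0,\quad\phi_s(0)=k .
\end{equation}
This equation has the first integral
\begin{equation}\label{first}
\phi_s^2-4\sin^2\frac{\alpha-\phi}{2}=k^2-k_0^2,\qquad k_0:=2\sin\frac\alpha2 .
\end{equation}
The surface becomes horizontal only if $k=k_0$, which is the law.

\medskip

In \cite{GH}, the remainders are absorbed by a third derivative of the height, which bending controls. Surface tension gives no such control. We therefore estimate $\mathcal R$ pointwise and apply \eqref{entropy0} after rescaling.

Section \ref{sec3} contains the estimate of $\mathcal R$ and the proofs of Theorem \ref{main}(i) and Theorem \ref{finger}. Section \ref{sec4} treats arbitrary steady states and ends the proof of Theorem \ref{main}. Three lemmas on the reduced equation are proved in the appendix. We write $a\approx b$ when $a/b$ is bounded above and below by positive constants.

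\section{Steady solutions and technical lemmas}\label{sec3}

We use the local Schauder estimate for the Stokes system \cite{ADN,SS} in the following form. Let the boundary of a bounded domain $\mathcal O$ contain a $C^{3,1/2}$ arc $\Sigma$ and possibly a segment $\Sigma_0$ at positive distance from it. Let $(v,q)$ be a weak solution of the homogeneous Stokes system in $\mathcal O$, with $v=0$ on $\Sigma_0$ and with $v\cdot n=d_1$, $\tau\cdot D(v)n=d_2$ on $\Sigma$. Then, on any subdomain at positive distance from the rest of $\partial\mathcal O$,
\begin{equation}\label{schauder}
\|v\|_{C^{2,1/2}}+\|\nabla q\|_{C^{0,1/2}}\le C\big(\|v\|_{L^2(\mathcal O)}+\|d_1\|_{C^{2,1/2}(\Sigma)}+\|d_2\|_{C^{1,1/2}(\Sigma)}\big).
\end{equation}
The constant depends only on these distances and on the $C^{3,1/2}$ character of $\Sigma$.

\subsection{Elliptic estimate}

In this subsection the domain and the flux are given. The function $\eta$ is any $2$-Lipschitz function with $m=\inf\eta>0$, and we set
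\[
U=1+|Q|/m .
\]
We cut $\Omega$ into cells whose length is comparable to their thickness. Let $\xi(t)=\int_0^t\eta^{-1}$ and $\Omega_j=\Omega\cap\{j<\xi<j+1\}$ for $j\in\mathbb Z$. Let $\Gamma_j$ be the top of $\Omega_j$ and $h_j$ the value of $\eta$ at $\xi=j$. We have $|\partial_\xi\log\eta|\le2$, so the domains $h_j^{-1}\Omega_j$ are uniformly Lipschitz and of unit size. For a function $f$ on $\Gamma$ we put
\[
|f|_j=\sup|f|+h_j^{1/2}[f]_{1/2},
\]
where the supremum and the H\"older seminorm are taken on $\Gamma_{j-1}\cup\Gamma_j\cup\Gamma_{j+1}$. The flatness of the surface is measured by
\[
\omega_j=|\theta|_j+h_j|\theta_s|_j+h_j^2|\theta_{ss}|_j\in[0,\infty].
\]

Let $\mathcal V$ be the space of $\varphi\in H^2(\Omega)$ with bounded support such that $\varphi=0$ on $\partial\Omega$ and $\nabla\varphi=0$ on the plate. In terms of stream functions, the form $2\int D(u):D(v)$ is
\[
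\mathcal B(\psi,\varphi)=\int_\Omega(\psi_{yy}-\psi_{xx})(\varphi_{yy}-\varphi_{xx})+4\psi_{xy}\varphi_{xy}.
\]
Write $e_j(\varphi)=\|\nabla^2\varphi\|_{L^2(\Omega_j)}$. A weak solution of \eqref{stokes} with flux $Q$ is a function $\psi$ such that $\sup_je_j(\psi)<\infty$, $\mathcal B(\psi,\cdot)=0$ on $\mathcal V$, and
\begin{equation}\label{bc}
\psi=0,\ \ \psi_y=-1\ \text{ on the plate},\qquad \psi=-Q\ \text{ on }\Gamma .
\end{equation}

\begin{proposition}\label{elliptic}
There are universal constants $C$ and $\nu\in(0,1)$ with the following properties.
\begin{enumerate}
\item[(a)] There is a unique weak solution, and $e_j(\psi)\le CU$ for all $j$. Every classical solution with flux $Q$ and bounded velocity coincides with it.
\item[(b)] If $\omega_j\le B$ for $|j-i|\le3$, then the solution is classical near $\Omega_i$, it satisfies $|u|\le C_BU$ in $\Omega_i$, and
\begin{equation}\label{Rest}
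|\mathcal R|_i\le C_B\,U\sup_j e^{-\nu|i-j|}\min(\omega_j,1).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{First step: lifting of the boundary conditions.}
As in \cite[Section 4.2]{GH}, we insert the true thickness in the cubic profile:
\[
\psi_0=-y+(\eta(t)-Q)\,\chi\big(y/\eta(t)\big).
\]
We need a cruder lifting where the surface is not flat. Fix a smooth function $\chi_1$ which vanishes near $0$ and equals $1$ on $[e^{-2},\infty)$. Set
\[
\Psi_j=\psi_0\ \text{ if }\omega_j\le1,\qquad \Psi_j=-y+(y-Q)\chi_1(y/h_j)\ \text{ otherwise}.
\]
Let $\zeta_j=\zeta_0(\xi-j)$ be a smooth partition of unity, with $\zeta_j$ supported in $|\xi-j|<1$. Then $\Psi=\sum_j\zeta_j\Psi_j$ satisfies \eqref{bc}, and $|\nabla\Psi|+h_j|\nabla^2\Psi|\le CU$ in $\Omega_j$.

\smallskip
\emph{Second step: cancellation of the leading term.}
The Poincar\'e and Korn inequalities give, for every $\varphi$ vanishing with its gradient on the plate,
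\begin{equation}\label{korn}
h_j^{-2}\|\varphi\|_{L^2(\Omega_j)}+h_j^{-1}\|\nabla\varphi\|_{L^2(\Omega_j)}\le Ce_j(\varphi),\qquad e_j(\varphi)\le C\|D(\varphi_y,-\varphi_x)\|_{L^2(\Omega_j)} .
\end{equation}
We claim that, for $\varphi\in\mathcal V$,
\begin{equation}\label{residual}
|\mathcal B(\Psi,\varphi)|\le\sum_jr_j\,e_j(\varphi),\qquad r_j=CU\max_{|l-j|\le2}\min(\omega_l,1).
\end{equation}
Writing $\varphi=\sum\zeta_l\varphi$ and using \eqref{korn}, we may suppose that $\varphi$ is supported in $|\xi-l|<1$. Let $\omega=\max_{|j-l|\le1}\omega_j$. If $\omega>1$, the Cauchy--Schwarz inequality is enough. Otherwise $\Psi=\psi_0$ and $|\eta'|+\eta|\eta''|\le C\omega$ on the support of $\varphi$.

We pass to the coordinates $(t,y)$, in which the operator $\partial_y^2-\partial_x^2$ becomes $\partial_y^2+2\partial_t\partial_y$. The second derivatives of $\psi_0$ which involve $\partial_t$ are bounded by $CU\omega/h_l$. Up to terms allowed in \eqref{residual}, $\mathcal B(\psi_0,\varphi)$ is therefore equal to
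\[
\iint a\,(\partial_y^2\varphi+2\partial_t\partial_y\varphi)\,dy\,dt,\qquad a=\partial_y^2\psi_0=\frac{3(\eta-Q)(\eta-y)}{\eta^3}.
\]
The function $a$ is affine in $y$ and vanishes on $\Gamma$. Hence
\[
\int_0^\eta a\,\partial_y^2\varphi\,dy=\big[a\,\partial_y\varphi-\varphi\,\partial_ya\big]_0^\eta=0,\qquad \iint a\,\partial_t\partial_y\varphi=-\iint\partial_ta\,\partial_y\varphi .
\]
Since $|\partial_ta|\le CU\omega/h_l^2$, the claim follows from \eqref{korn}.

\smallskip
\emph{Third step: weighted energy estimate.}
This is an estimate of Saint-Venant type, as in \cite{LS}. Let $\psi$ be a weak solution, $\varphi=\psi-\Psi$ and $w(\xi)=\exp(-4\nu\sqrt{1+(\xi-i)^2})$. By density, $w\varphi$ is an admissible test function. We have $|w'|+|w''|\le C\nu w$ and $\eta|\nabla\xi|+\eta^2|\nabla^2\xi|\le C$. So \eqref{korn} and \eqref{residual} yield
\[
(c-C\nu)\sum_jw(j)e_j(\varphi)^2\le\mathcal B(\varphi,w\varphi)=-\mathcal B(\Psi,w\varphi)\le C\sum_jw(j)r_je_j(\varphi).
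\]
We fix $\nu$ small and obtain
\begin{equation}\label{SV}
e_i(\psi-\Psi)\le C\sup_je^{-\nu|i-j|}r_j .
\end{equation}
The same computation with $r_j=0$ proves uniqueness. For existence, we solve for $\varphi$ in $\{|\xi|<L\}$, with $\varphi=0$ and $\nabla\varphi=0$ at both ends, by the Lax--Milgram lemma. Estimate \eqref{SV} holds uniformly in the integer $L$, and we let $L\to\infty$.

If $\psi$ is a classical solution with bounded velocity, then $\nabla\varphi$ and $\varphi/\eta$ are bounded. Test with $\zeta^4\varphi$, where $\zeta(\xi)$ is a cut-off of unit width equal to $1$ on $\Omega_j$. Young's inequality and \eqref{korn} bound $e_j(\varphi)$ independently of $j$. Thus $\psi$ is a weak solution, and (a) is proved.

\smallskip
\emph{Fourth step: pointwise estimate.}
We apply \eqref{schauder} on the union of the cells with $|j-i|\le2$, rescaled by $h_i^{-1}$. With $v=u+e_1$, it gives $|u|\le C_BU$ and $|\mathcal R|_i\le C_BU$. This proves (b) if $\omega:=\max_{|j-i|\le3}\omega_j>1$.

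If $\omega\le1$, let $(u^i,p^i)$ be the polynomial solution \eqref{flat} with $h=h_i$. On these cells $\Psi=\psi_0$ and $|\eta/h_i-1|\le C\omega$. In the rescaled variables, the $L^2$ norm of $v=u-u^i$ is thus bounded by the right-hand side of \eqref{Rest}, thanks to \eqref{SV} and \eqref{korn}. Its boundary data are
\[
d_1=u^i_1(h)\sin\theta,\qquad d_2=-\tfrac12\partial_yu_1^i(h)\cos2\theta .
\]
Both are $O(U\omega)$ in the norms of \eqref{schauder}, because $\partial_yu_1^i(h_i)=0$. Finally, the normal stress of $(u^i,p^i)$ on $\Gamma$ is $-p^i-\partial_yu_1^i(h)\sin2\theta$. Its derivative along $\Gamma$ differs from $3(h-Q)/h^3$ by $O(U\omega/h_i^2)$ in the norm $|\cdot|_i$. This gives \eqref{Rest}.
\end{proof}

\subsection{Construction of steady solutions}\label{construction}

We prove Theorem \ref{main}(i). Following the splitting of \cite{Pu}, we compute the surface from a given remainder, and then a new remainder from the flow under that surface.

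Let $I=[k_0/2,2k_0]$, and for $k\in I$ set $Q=c_*\eps^2/k$. Fix $s_0>0$ such that $3s_0\le k/4$ and $6ks_0\le\alpha/4$ for all $k\in I$. Let $\zeta(s)$ be a cut-off equal to $1$ for $s\le s_0$ and to $0$ for $s\ge2s_0$. The expected thickness is
\[
\bar h(s)=\eps^2+\frac{s_+^2}{1+s_+}.
\]
Let $\|f\|_s=\sup|f|+\bar h(s)^{1/2}[f]_{1/2}$, computed on the interval $|s'-s|\le\bar h(s)/2$. With $\beta=\nu/2$ we define
\[
\mathcal K=\big\{f:\ \|f\|_s\le K\eps^3\,\bar h(s)^{-2}\min(\bar h(s),1)^\beta\ \text{ for all }s\big\}.
\]
This set is convex, and compact for locally uniform convergence. Given $(f,k)\in\mathcal K\times I$, we consider
\begin{equation}\label{frozen}
h_s=\sin\theta,\qquad\theta_{ss}=\sin(\theta-\alpha)+\zeta\eps^3\frac{h-Q}{h^3}+f .
\end{equation}
Below, $\eps$ is small depending on $K$, the constants $c,C$ do not depend on $K$, and all limits as $\eps\to0$ are uniform in $(f,k)$.

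\smallskip
\emph{First step: the film.}
In the variables \eqref{inner}, and for $s\le s_0$, system \eqref{frozen} reads
\[
H'=\frac{\sin\eps\vartheta}{\eps},\qquad\vartheta''=\frac{H-1}{H^3}+\frac{Q^2}{\eps^3}\big(\sin(\eps\vartheta-\alpha)+f\big).
\]
The last term is $O(\eps+K\eps^{2\beta})$. The system is therefore a perturbation of \eqref{LLode} which is small together with its derivative in $Y$. The linearization of \eqref{LLode} at $(1,0,0)$ is hyperbolic, with one unstable direction.

We translate $H_*$ so that $Y_*$ lies well inside a small fixed neighbourhood of $(1,0,0)$ for $X\le0$. The Lyapunov--Perron contraction gives a unique solution in this neighbourhood on $(-\infty,0]$ such that $Y(0)-Y_*(0)$ has no unstable component. It converges to $Y_*$ uniformly on $(-\infty,0]$, and its forward continuation converges locally uniformly.

Lemma \ref{matching} continues it up to $s=3s_0$, with $k/2\le\kappa\le2k$ for $s\ge s_1$. Indeed, by the choice of $s_0$ this bound keeps $\theta$ in $(0,\alpha/2]$. We call the solution $(h^-,\theta^-)$. It satisfies
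\begin{equation}\label{filmbounds}
h^-\approx\bar h,\qquad|\theta^-|\le C\bar h^{1/2},\qquad|\theta^-_s|\le C\qquad\text{on }(-\infty,3s_0],
\end{equation}
and $\theta^--\phi_k\to0$ in $C^1([s_0,3s_0])$.

\smallskip
\emph{Second step: the bath.}
On $[2s_0,\infty)$ we solve $\theta_{ss}=\sin(\theta-\alpha)+f$ with $\theta(2s_0)=\theta^-(2s_0)\in[c,\alpha/2]$. Let $\phi^+$ be the translate of $\phi_{k_0}$ which takes this value at $2s_0$. It increases to $\alpha$ exponentially fast, and $\cos(\phi^+-\alpha)\ge c$.

By the maximum principle, with barrier $(L+s)^{-2}$ and $L$ large, the Dirichlet operator $-\partial_s^2+\cos(\phi^+-\alpha)$ has a bounded inverse for the norm $\sup(1+s)^2|\cdot|$. A contraction gives a unique solution $\theta^+$ close to $\phi^+$ in this norm, and
\[
|\theta^+-\phi^+|+|\theta^+_s-\phi^+_s|\le CK\eps^3(1+s)^{-2}.
\]
The function $v=\theta^+-\alpha$ solves $v_{ss}-v=F$, with $F=f+\sin v-v$. We have $\|F\|_s\le C\bar h^{-2}$, since $\sin v-v$ and its derivative are $O(s^{-6})$. Extend $F$ by a constant to the left of $2s_0$. Then $v$ is the sum of $-\frac12e^{-|\cdot|}*F$ and a bounded multiple of $e^{-s}$. This convolution preserves H\"older bounds with polynomial weights, so that
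\begin{equation}\label{bathbounds}
\|\theta^+-\alpha\|_s+|\theta_s^+|+\|\theta^+_{ss}\|_s\le C\bar h^{-2}\qquad\text{on }[2s_0,\infty).
\end{equation}

\smallskip
\emph{Third step: the new remainder.}
We glue $\theta^-$ to $\theta^+$ by a fixed partition of unity on $[2s_0,3s_0]$, and we continue $h^-$ by $h_s=\sin\theta$. The resulting curve satisfies \eqref{slope}, $h\approx\bar h$ and $U\le C$. For $s\le3s_0$, equation \eqref{frozen} gives
\[
\bar h^2\|\theta^-_{ss}\|_s\le C\big(\bar h^2+(1+K)\eps^3\big)\le C\bar h^{1/2}.
\]
With \eqref{filmbounds} and \eqref{bathbounds}, we get $\omega_j\le C\min(h_j,1)^{1/2}$ for all $j$. Since $h_j\le e^{2|i-j|}h_i$, Proposition \ref{elliptic} provides a flow with flux $Q$ such that $\|u\|_\infty\le C$ and $|\mathcal R|_i\le C\min(h_i,1)^\beta$. Hence
\[
\tilde f:=\Ca\,N_s-\zeta\eps^3\frac{h-Q}{h^3}=\frac{\eps^3\mathcal R}{3h^2}+(1-\zeta)\eps^3\frac{h-Q}{h^3}
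\]
satisfies the bound defining $\mathcal K$ with a constant independent of $K$. We take $K$ equal to this constant, so that $\tilde f\in\mathcal K$.

\smallskip
\emph{Fourth step: fixed point.}
Let $J=\theta^-_s(2s_0)-\theta^+_s(2s_0)$, and let $\Pi$ be the projection of $\R$ onto $I$. The map
\[
(f,k)\longmapsto\big(\tilde f,\Pi(k-J)\big)
\]
is continuous on $\mathcal K\times I$. Indeed, along a convergent sequence of data, the curves and the flows are locally bounded in $C^{3,1/2}$ and $C^{2,1/2}$ respectively. Their limit points are identified by the uniqueness statements of the first two steps and of Proposition \ref{elliptic}(a).

The Schauder--Tychonoff theorem gives a fixed point. As $\eps\to0$,
\[
J=\partial_s\phi_k(2s_0)-2\sin\frac{\alpha-\phi_k(2s_0)}2+o(1).
\]
By \eqref{first}, $J<0$ at the left end of $I$ and $J>0$ at the right end. Hence $J=0$ at the fixed point. Then $\theta^-=\theta^+$ on $[2s_0,3s_0]$, so that \eqref{frozen} holds on $\R$. Since $f=\tilde f$, this is \eqref{normal}. Finally $h\le2Q$ for $s\le0$, and Theorem \ref{main}(i) is proved. Note that, by \eqref{bathbounds}, the altitude of the surface has a finite limit in the bath. \qed

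\subsection{Construction of the finger}

We prove Theorem \ref{finger} by the same scheme, with the term $\sin(\theta-\alpha)$ removed from \eqref{frozen}. The problem is invariant under dilations, so we may fix the position $s=\pi/2$ of the tip and leave $R$ free. We take $s_0=1/4$ and $I=[1-\iota,1+\iota]$ with $\iota$ small. The functions of $\mathcal K$ are now defined on $(-\infty,\pi/2]$ and are required to vanish at $\pi/2$.

The first step above, with $\gr=0$ in Lemma \ref{matching}, gives a solution on $(-\infty,\pi/2]$. It satisfies the bounds \eqref{filmbounds} there, and $\theta^--ks\to0$ in $C^1([s_0,\pi/2])$. Set
\[
J=\theta^-(\pi/2)-\pi/2,\qquad\theta=\theta^--J(1-\zeta),\qquad R=h(\pi/2),
\]
where $h$ continues $h^-$ by $h_s=\sin\theta$. For small $\iota$, the angle $\theta$ increases to $\pi/2$ on $[s_0,\pi/2]$. Since $\theta_{ss}(\pi/2)=0$, the curve and its mirror image in $\{y=R\}$ form a curve of class $C^{3,1/2}$.

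The lower half of the liquid domain lies under a $2$-Lipschitz graph $\eta$, equal to $R$ ahead of the tip. Proposition \ref{elliptic}(a) gives a weak solution there. We extend $\psi+Q$ oddly across $\{y=R\}$. The extension is a weak solution in the whole liquid domain: the odd part of a test function restricts to an element of $\mathcal V$, and the even part contributes zero.

We estimate $N_s$ by \eqref{Rest}, except in the few cells next to the tip. There $h\approx1$, and we use \eqref{schauder} in the whole domain. As before, $u$ is bounded and $\tilde f$ satisfies the bound defining $\mathcal K$. Moreover $\tilde f(\pi/2)=0$, because $N$ is symmetric.

Since $J=(k-1)\pi/2+o(1)$, the fourth step gives a fixed point with $J=0$. This is a steady finger, and $k\to1$, $R\to1$ as $\eps\to0$. By Lemma \ref{end}, $h$ tends to $Q=c_*\eps^2/k$ at $-\infty$. \qed

\section{Proof of Theorem \ref{main}}\label{sec4}

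It remains to prove (ii) and (iii). We consider a sequence of steady states with $Q>0$ and $\Ca\,\|u\|_\infty\to0$. We omit the index, and all statements hold from some rank on. We set
\[
\delta=\eps\,U^{1/3},\qquad U=1+Q/m .
\]
By \eqref{Qm} and $\|u\|_\infty\ge1$, we have $\eps\le\delta\to0$. The proof has three parts. We first bound the derivatives of $\theta$. We then prove a distance estimate, which shows that $U$ is bounded. Finally we identify the profile and compute $Q$.

\subsection{Regularity estimate}

\begin{proposition}\label{regularity}
There is a constant $B$ such that $\omega_j\le B$ whenever $|j-i|\le3$ and $\Gamma_i$ meets $\{h\le1\}$. For such $i$ we have $\Ca\,|h^2N_s|_i\le C\delta^3$. Moreover $\Ca\,N_s\to0$ uniformly on $\{h\ge1\}$. In particular, on all of $\Gamma$,
\begin{equation}\label{crude}
|\kappa_s-\sin(\theta-\alpha)|\le C\delta^3h^{-2}+o(1).
\end{equation}
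\end{proposition}

\begin{proof}
Let $\varrho=\min(h,1)$. Let $r(s)$ be the supremum of the numbers $r\le\varrho(s)/10$ such that
\[
r\sup|\theta_s|+r^2\sup|\theta_{ss}|+r^{5/2}[\theta_{ss}]_{1/2}\le1\quad\text{on }[s-r,s+r].
\]
We claim that $r\ge c\varrho$ for all steady states with $\Ca\|u\|_\infty\le c$, if $c$ is small. Otherwise there are steady states with $\Ca\|u\|_\infty\to0$ and points $\bar s$ with $r(\bar s)/\varrho(\bar s)\to0$. Choose $L\to\infty$ with $Lr(\bar s)/\varrho(\bar s)\to0$.

We use the doubling argument of \cite{PQS}. If $r(s)<r(\bar s)/2$ at some point with $|s-\bar s|\le Lr(\bar s)$, we replace $\bar s$ by $s$ and repeat. The total displacement is $o(\varrho)$, and the process stops because $r$ is locally bounded below. We may thus assume that $r\ge r(\bar s)/2$ for $|s-\bar s|\le Lr(\bar s)$.

Take $r(\bar s)$ as the unit of length. The rescaled curves are bounded in $C^{3,1/2}$ on intervals which exhaust $\R$. By \eqref{schauder}, with $d_1=d_2=0$, the rescaled $N_s$ is bounded in $C^{0,1/2}_{\rm loc}$ by $C\|u\|_\infty$. The gravity term in \eqref{normal} is multiplied by $r(\bar s)^2\to0$. Hence $\theta_{ss}\to0$ in $C^{0,1/2}_{\rm loc}(\R)$. As $\theta$ is bounded, also $\theta_s\to0$ locally uniformly. Then $2r(\bar s)$ is admissible in the definition of $r(\bar s)$, which is absurd.

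The claim bounds $\omega_j$ in the cells considered, and Proposition \ref{elliptic}(b) gives $|h^2N_s|_i\le CU$ there. Where $h\ge1$, the claim and \eqref{schauder} give $|N_s|\le C\|u\|_\infty$.
\end{proof}

The next lemma expresses that a strongly convex arc, when followed upwards, would violate \eqref{slope}.

\begin{lemma}\label{curvature}
There are constants $A,C$ such that
\[
\kappa\le A\delta^2/m\ \text{ where }\theta\le\alpha/2,\qquad\kappa\le A\delta^2/h\ \text{ where }\theta\le0,\qquad m\le C\delta^2 .
\]
\end{lemma}

\begin{proof}
By \eqref{crude}, there is $c_1>0$ such that
\begin{equation}\label{oneside}
\kappa_s\le-2c_1+C\delta^3h^{-2}\qquad\text{where }\theta\le\alpha/2 .
\end{equation}
Let $\theta(\bar s)\le\alpha/2$. Set $l=h(\bar s)$ if $\theta(\bar s)\le0$, and $l=m$ otherwise. Suppose that $\bar\kappa:=\kappa(\bar s)>A\delta^2/l$.

On any interval $[s,\bar s]$ where $\kappa\ge\bar\kappa/2$, we have $\theta\le\theta(\bar s)$, $h\ge l$ and $h_{ss}=\kappa\cos\theta\ge\bar\kappa/4$. Thus $h(\sigma)\ge l+\bar\kappa(\sigma-s_*)^2/8$ on this interval, where $s_*$ is the minimum point of $h$ in it. Integrating \eqref{oneside}, we find
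\[
\kappa(s)\ge\bar\kappa-C\delta^3l^{-3/2}\bar\kappa^{-1/2}\ge(1-CA^{-3/2})\bar\kappa\ge\tfrac34\bar\kappa
\]
if $A$ is large. By continuity $\kappa\ge\bar\kappa/2$ on $(-\infty,\bar s]$, which contradicts \eqref{slope}. This proves the first two bounds.

The conditions at infinity provide an interval $[s_2,s_3]$ on which $\alpha/4\le\theta\le\alpha/2$, with $\theta(s_2)=\alpha/4$ and $\theta(s_3)=\alpha/2$. Suppose that $A\delta^2/m<\min(\alpha/8,c_1)$. Then $s_3-s_2\ge2$. On $[s_3-1,s_3]$ we have $h\ge\sin(\alpha/4)$, and hence $\kappa_s\le-c_1$. Since $\kappa(s_3)\ge0$, we get $\kappa(s_3-1)\ge c_1$. This contradicts the first bound.
\end{proof}

We can now pass from the Stokes equations to the Reynolds model.

\begin{lemma}\label{blowup}
Let $l\approx m$ and $d\approx\delta$, and let $\bar s$ be a sequence of points. Set $X=d(s-\bar s)/l$, $H=h/l$ and $\vartheta=\theta/d$. Then $|\vartheta''|\le C$ on $\R$. If $(H,\vartheta,\vartheta')$ is bounded at $X=0$, a subsequence converges locally uniformly to $(\bar H,\bar H',\bar H'')$, where $\inf\bar H>0$ and
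\begin{equation}\label{ab}
\bar H'''=\frac{a\bar H-b}{\bar H^3}\ \text{ on }\R,\qquad a=\lim\frac{\eps^3}{d^3},\quad b=\lim\frac{\eps^3Q}{d^3l}.
\end{equation}
\end{lemma}

\begin{proof}
We have $H\ge c$, $H'=d^{-1}\sin(d\vartheta)$ and $\vartheta''=l^2d^{-3}\kappa_s$. Lemma \ref{curvature} gives $l^2d^{-3}\le C\delta$. The bound on $\vartheta''$, and with it compactness, follows from \eqref{crude}.

On a bounded interval of $X$ we then have $h\le C\delta^2$, $|\theta|\le C\delta$ and $h|\kappa|\le C\delta^2$. Proposition \ref{regularity} and \eqref{normal} give $h_j^2|\theta_{ss}|_j\le C\delta^3$. Hence $\omega_j\le C\delta$ there. Each unit subinterval contains at least $c/\delta$ cells, so \eqref{Rest} shows that $\mathcal R/U\to0$ locally uniformly in $X$. It remains to multiply \eqref{exact} by $l^2d^{-3}$ and to pass to the limit.
\end{proof}

\subsection{Distance estimate}

\begin{proposition}\label{distance}
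We have $m\ge Q/3$.
\end{proposition}

\begin{proof}
Suppose that $Q>3m$ along a subsequence. For each steady state, minimizing $h(s)+\lambda s^2$ and letting $\lambda\to0$ gives points at which $h\to m$, $\theta\to0$ and $\liminf\kappa\ge0$. We can therefore choose $\bar s$ such that
\[
h(\bar s)\le(1+\delta)m,\qquad|\theta(\bar s)|\le\delta^2,\qquad-\delta^2/m\le\kappa(\bar s)\le A\delta^2/m .
\]
The last inequality comes from Lemma \ref{curvature}.

We apply Lemma \ref{blowup} with $l=m$ and $d=\delta$. The limit solves \eqref{ab} with $a+b=1$ and $b\ge3a$, and it satisfies $\bar H(0)=1$, $\bar H'(0)=0$. By Lemma \ref{curvature}, $\bar H\bar H''\le A$ wherever $\bar H'<0$. The monotonicity formula, in the form of Lemma \ref{ode}(a), then gives $a-b/2\ge0$. This is a contradiction.
\end{proof}

Hence $U\le4$ and $\delta\approx\eps$. Lemma \ref{curvature} now gives $m\le C\eps^2$, and Theorem \ref{main}(ii) is proved.

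\subsection{Computation of the film thickness}

Under the hypothesis of (iii) we have $Q/3\le m\le MQ$. So $k=c_*\eps^2/Q$ is bounded below, and Lemma \ref{blowup} applies with $l=Q$, $d=\eps$ and $a=b=1$. These are the variables \eqref{inner}.

\smallskip
\emph{Step 1: the inner profile.}
We place the origin $s=0$ at the first point where $h=2MQ$. For $X\le0$ we have $1/3\le H\le2M$. Every unit interval of this half-line contains a point where $|H'|\le2M$, and at this point $|\vartheta|\le C$ by \eqref{slope}. Since $|\vartheta''|\le C$, the vector $Y$ is uniformly bounded on $(-\infty,0]$.

Every limit given by Lemma \ref{blowup} with $\bar s=0$ solves \eqref{LLode}, is bounded on $(-\infty,0]$ and equals $2M$ at $0$. By Lemma \ref{ode}(b) it is the translate of $H_*$ with this value. Thus $Y\to Y_*$ locally uniformly.

If we centre Lemma \ref{blowup} instead at points whose coordinates $X$ tend to $-\infty$, every limit is bounded on $\R$. By Lemma \ref{ode}(b) it is equal to $1$. Therefore
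\[
\limsup_{X\to-\infty}|Y-(1,0,0)|\longrightarrow0 .
\]
Lemma \ref{end} shows that $h$ has a limit $h_\infty$ at $-\infty$, and that $h_\infty/Q\to1$.

\smallskip
\emph{Step 2: the static meniscus.}
By \eqref{crude}, Lemma \ref{matching} applies with $S=k/4$. It gives $\frac k2(\frac k4-s_1)\le\theta(S)\le\frac{5\pi}8$, so that $k$ is bounded. Along a subsequence, $k\to\bar k>0$. The same lemma shows that $\theta\to\phi:=\phi_{\bar k}$ in $C^1_{\rm loc}((0,\bar k/4))$, and that $h$ converges there to
\[
h_0(s)=\int_0^s\sin\phi .
\]
The right-hand side of \eqref{crude} tends to zero wherever $h$ is bounded below. By continuous dependence, both convergences persist as long as $h_0>0$.

\smallskip
\emph{Step 3: conclusion.}
Suppose that $\bar k>k_0$. By \eqref{first}, $\phi_s$ has a positive lower bound. So $\phi$ exceeds $5\pi/8$ while $h_0>0$, which contradicts \eqref{slope}.

Suppose that $\bar k<k_0$. Then $\phi$ reaches a maximum smaller than $\alpha$, and decreases afterwards to values below $-\pi/8$. By \eqref{slope}, $h_0$ must therefore return to zero at a point where $-\pi/8\le\phi<0$. On the other hand, $m\approx\eps^2$ because $k$ is bounded. Lemma \ref{curvature} thus gives $h_{ss}\le C$ wherever $h_s\le0$. Since $h$ stays positive, it follows that $h_s^2\le2Ch$ at such points. In the limit, $\sin^2\phi\le2Ch_0$ where $\phi<0$ and $h_0>0$. This is impossible near the return point.

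Hence $\bar k=k_0$, and the whole sequence satisfies $Q/\eps^2\to c_*/k_0$. As $\eps^2=3^{2/3}\Ca^{2/3}$, Theorem \ref{main} is proved. \qed

\appendix

\section{Technical lemmas for the reduced equation}

\subsection{The monotonicity formula}

\begin{lemma}\label{ode}
Let $a\ge0$ and $b>0$. Let $H$ solve $H'''=(aH-b)/H^3$ on $\R$, with $\inf H>0$, and set
\[
\mathcal S=H'H''+\frac aH-\frac b{2H^2}.
\]
\begin{enumerate}
\item[(a)] If $HH''\le A$ wherever $H'<0$, for some $A>0$, then $\mathcal S\ge0$ on $\R$.
\item[(b)] Equation \eqref{LLode} has a strictly increasing convex solution $H_*$ on $\R$ with $H_*(-\infty)=1$ and $0<H_*''(+\infty)<\infty$. If $a=b=1$ and $H$ is bounded on $(-\infty,0]$, then $H\equiv1$ or $H$ is a translate of $H_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\mathcal S'=|H''|^2$. Assume first that $H$ is bounded on $(-\infty,0]$. By the equation and interpolation, so are its first four derivatives. Then $\mathcal S$ is bounded and $H''$ is square integrable there. Hence $H''\to0$ at $-\infty$, and by interpolation $H'\to0$ and $H'''\to0$. It follows that $a>0$, $H\to b/a$ and $\mathcal S\to a^2/(2b)$. This proves (a) in this case.

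Otherwise there are points $X_j\to-\infty$ with $H(X_j)\to\infty$ and $H'(X_j)<0$. The function $|H'|^2-2A\log H$ is non-decreasing as long as $H'<0$. Following it from $X_j$ until $H'=0$ or $X=0$, we find $|H'(X_j)|^2\le2A\log H(X_j)+C$. Thus $H'H''\ge-A|H'|/H\to0$ at the points $X_j$, and $\liminf\mathcal S(X_j)\ge0$. Since $\mathcal S$ is non-decreasing, (a) follows.

Now let $a=b=1$. The eigenvalues of the linearization at $H=1$ are the cube roots of unity. The unstable manifold is thus a curve tangent to $(1,1,1)$, and by the first paragraph every solution considered in (b) lies on it. On one of its branches, $H-1$, $H'$ and $H''$ are negative near $-\infty$. They remain negative, and $H$ reaches zero at a finite point. On the other branch they remain positive. This solution $H_*$ is global, because $0<H_*'''\le1$. It grows at least quadratically, so $H_*'''$ is integrable and $H_*''$ has a finite positive limit.
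\end{proof}

\subsection{Estimates at the two ends of the inner region}

In the next two lemmas we consider a sequence of curves with $\eps\to0$ and $0<Q\le C\eps^2$, and we use the variables \eqref{inner}. We set $\gr=1$ for the plate and $\gr=0$ for the finger.

\begin{lemma}\label{matching}
Let $k=c_*\eps^2/Q$, and assume that $Y\to Y_*$ locally uniformly, for some translate of $H_*$. One can choose $s_1\to0$ such that $0<\theta(s_1)\to0$, such that $Y-Y_*\to0$ uniformly for $0\le s\le s_1$, and such that the following holds. Let $S\le2k$ and $\gr S\le k/4$. Suppose that, on $[s_1,S]$ and for a fixed $K$,
\[
\theta\le5\pi/8,\qquad|\kappa_s-\gr\sin(\theta-\alpha)|\le K\eps^3\big(h^{-2}+(ks^2)^{-2}\big)+o(1).
\]
Then, uniformly on $[s_1,S]$,
\[
\kappa(s)=k+\gr\int_{s_1}^s\sin(\theta-\alpha)+o(k),\qquad k/2\le\kappa\le2k .
\]
\end{lemma}

\begin{proof}
Let $X_1\to\infty$ so slowly that $\eps X_1\to0$ and $Y-Y_*\to0$ uniformly on $[0,X_1]$. Set $s_1=QX_1/\eps$. Then $0<\theta(s_1)\to0$, $\kappa(s_1)\sim k$ and $h(s_1)\sim ks_1^2/2$.

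As long as $\kappa\ge k/2$, we have $h_s=\sin\theta\ge\theta/3\ge k(s-s_1)/6$. Hence $h\ge cks^2$. The integral of the error is then at most
\[
C\eps^3k^{-2}s_1^{-3}+o(1)S\le CkX_1^{-3}+o(k)=o(k).
\]
The gravity term contributes at most $k/4$. The bound $\kappa\ge k/2$ is thus strictly improved, and it holds up to $S$.
\end{proof}

\begin{lemma}\label{end}
Assume that $U\le C$ and that $\kappa_s=\gr\sin(\theta-\alpha)+\Ca\,N_s$ near $s=-\infty$, where $N$ is the normal stress of the weak solution of Proposition \ref{elliptic}. Assume also that $\limsup_{j\to-\infty}\omega_j\le C$ and that $\limsup_{X\to-\infty}|Y-(1,0,0)|\to0$. Then, from some rank on, $h$ tends at $-\infty$ to the root $h_\infty=Q(1+O(\eps))$ of
\[
\eps^3(h_\infty-Q)=\gr\,h_\infty^3\sin\alpha .
\]
\end{lemma}

\begin{proof}
Let $W=Y-(h_\infty/Q,0,0)$, and set
\[
\bar w=\limsup_{X\to-\infty}|W|,\qquad\bar\omega=\limsup_{j\to-\infty}\omega_j .
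\]
Estimate \eqref{Rest} gives $\limsup_{j\to-\infty}|\mathcal R|_j\le C\bar\omega$. We write the equation as
\[
\theta_{ss}=\gr\big(\sin(\theta-\alpha)+\sin\alpha\big)+\Big(\eps^3\frac{h-Q}{h^3}-\gr\sin\alpha\Big)+\frac{\eps^3\mathcal R}{3h^2}.
\]
The first term vanishes for $\theta=0$ and the second for $h=h_\infty$. Hence $\limsup h_j^2|\theta_{ss}|_j\le C\eps^3(\bar w+\bar\omega)$. Since $|\theta|+h|\theta_s|\le C\eps|W|$, we obtain $\bar\omega\le C\eps\bar w+C\eps^3\bar\omega$, that is, $\bar\omega\le C\eps\bar w$.

In the inner variables, the same equation has the form $W'=\mathsf AW+F$. Here $\mathsf A$ is the linearization of \eqref{LLode} at $H=1$, and
\[
\limsup_{X\to-\infty}|F|\le o(1)\bar w+C\bar\omega\le o(1)\bar w .
\]
The matrix $\mathsf A$ is hyperbolic and $W$ is bounded near $-\infty$. The variation of constants formula therefore gives $\bar w\le C\limsup|F|\le o(1)\bar w$. So $\bar w=0$.
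\end{proof}

\end{document}
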